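\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\H}{\mathbb{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Lane--Emden conjecture in $\H^1$]{The Lane--Emden conjecture in the first Heisenberg group and sharp Liouville-type results in $\H^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove the Lane--Emden conjecture in the first Heisenberg group: the Lane--Emden system has a positive solution if and only if its exponents lie on or above the critical hyperbola. In every $\H^n$, we prove the conjecture near the diagonal, and we obtain the sharp Liouville theorem for the $m$-sub-Laplacian when $m\ge n+1$. For the system, the existence half and Souplet's nonexistence range hold in all Carnot groups. The main argument uses neither moving planes nor a Jerison--Lee identity. It shows that a subcritical solution must concentrate on a set of dimension at least one.
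\end{abstract}

\maketitle

\section{Introduction and main results}\label{Sec1}

We consider the Lane--Emden system
\begin{equation}\label{LE}
Lu=v^p,\qquad Lv=u^q\quad\text{in }\G,
\end{equation}
where $p,q>0$, $\G$ is a Carnot group of homogeneous dimension $Q\ge3$, and $L=-\sum_jX_j^2$ is a sub-Laplacian (see Section~\ref{Sec2} for the notation). Our main example is the Heisenberg group $\H^n$ with its standard sub-Laplacian, for which $Q=2n+2$. The Lane--Emden conjecture states that \eqref{LE} has no positive solution precisely when
\begin{equation}\label{Sub}
\sigma:=\frac{Q}{p+1}+\frac{Q}{q+1}-(Q-2)>0.
\end{equation}
When $pq>1$, we set
$$\alpha:=\frac{2(p+1)}{pq-1}\quad\text{and}\quad\beta:=\frac{2(q+1)}{pq-1}.$$
Then \eqref{Sub} is equivalent to $\alpha+\beta>Q-2$. In $\R^N$, the radial case is due to Mitidieri~\cite{Mi} and Serrin and Zou~\cite{SZ2}. The case $N=3$ is due to Serrin and Zou~\cite{SZ1} and Pol\'a\v cik, Quittner and Souplet~\cite{PQS}. Souplet~\cite{So} settled the case $N=4$ and, in every dimension, the subcritical range where $\max(\alpha,\beta)>N-3$.

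In $\H^n$, the diagonal case $p=q$ reduces to the equation $Lu=u^p$, which is now well understood. Ma and Ou~\cite{MO} proved that it has no positive solution for $1<p<\frac{n+2}{n}$. For $p=\frac{n+2}{n}$, it is the CR Yamabe equation, whose finite-energy solutions were found by Jerison and Lee~\cite{JL}. The energy assumption was removed for $n=1$ by Catino, Li, Monticelli and Roncoroni~\cite{CLMR}. It was weakened for $n\ge2$ in~\cite{CLMR} and by Flynn and V\'etois~\cite{FV}, and then removed in the recent preprints of Li~\cite{Li} and Li, Liu and Ma~\cite{LLM}. This theory grew out of the divergence identity of~\cite{JL}, which is tied to explicit solutions and replaces the missing method of moving planes. No such identity is known for $p\ne q$, for quasilinear operators, or in general Carnot groups. In these settings, the nonexistence results we know of come from test functions or potential estimates and also apply to supersolutions (see~\cite{BCC,EK,DM,PV}). For \eqref{LE}, such arguments stop at $\max(\alpha,\beta)\ge Q-2$.

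\smallskip
Our first result solves the problem completely in $\H^1$:

\begin{theorem}\label{Th1}
Let $\G=\H^1$ and $p,q>0$. Then \eqref{LE} has a positive solution if and only if
$$\frac1{p+1}+\frac1{q+1}\le\frac12.$$
\end{theorem}

No symmetry, boundedness or condition at infinity is assumed. Theorem~\ref{Th1} follows from a result that holds in all Carnot groups:

\begin{theorem}\label{Th2}
Let $\G$ be a Carnot group with $Q\ge3$, and let $p,q>0$.
\begin{itemize}
\item[(i)] If $pq\le1$, or if $pq>1$, $\sigma>0$ and $\max(\alpha,\beta)>Q-3$, then \eqref{LE} has no positive solution.
\item[(ii)] If $\sigma\le0$, then \eqref{LE} has a bounded positive solution.
\end{itemize}
\end{theorem}

\begin{remark}
For $\G=\R^N$, part (i) is the theorem of Souplet~\cite{So}, with a different proof. For $p=q$ and $Q\ge4$, it shows that $Lu=u^p$ has no positive solution in any Carnot group when $p<\frac{Q-1}{Q-3}$, whereas supersolutions exist for $p>\frac{Q}{Q-2}$. Part (ii) shows that this equation has a positive solution for every $p\ge\frac{Q+2}{Q-2}$. When $\sigma=0$, existence can also be obtained variationally (see Garofalo and Vassilev~\cite{GV} for $p=q$ and Han~\cite{Han} for $\H^n$).
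\end{remark}

In higher-dimensional Heisenberg groups, we also obtain the conjecture in a strip around the diagonal, up to the critical hyperbola:

\begin{theorem}\label{Th3}
For each $n\ge2$, there exists $\varepsilon_n>0$ with the following property. If $\G=\H^n$, $p,q>0$ and $|p-q|<\varepsilon_n$, then \eqref{LE} has a positive solution if and only if $\sigma\le0$.
\end{theorem}

Our last result concerns the quasilinear equation
\begin{equation}\label{QL}
-\sum_jX_j\left(|\nabla u|^{m-2}X_ju\right)=u^q\quad\text{in }\H^n,
\end{equation}
where $\nabla u$ is the horizontal gradient. By a solution we mean a continuous weak solution with $\nabla u\in L^m_{\rm loc}$. We set $m^*:=\frac{Qm}{Q-m}$. In $\R^N$, Serrin and Zou~\cite{SZ3} proved that there is no positive solution for $m-1<q<m^*-1$. In $\H^n$, for $m\ne2$, we know of this only for $q\le\frac{Q(m-1)}{Q-m}$ (see~\cite{DM,PV}).

\begin{theorem}\label{Th4}
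Let $n\ge1$, $n+1\le m<2n+2$ and $m-1<q<m^*-1$. Then \eqref{QL} has no positive solution. The same conclusion holds for $2\le m<n+1$ and $m-1<q<m^*-1$, provided $\frac{mq}{q-m+1}>Q-1$.
\end{theorem}

The exponent $m^*-1$ is optimal, since the extremals of the Folland--Stein inequality give positive solutions for $q=m^*-1$ (see Vassilev~\cite{Va}).

\begin{remark}
For $n\ge2$, we do not prove the whole Lane--Emden conjecture. The subcritical exponents with $\max(\alpha,\beta)\le2n-1$ and $|p-q|\ge\varepsilon_n$ are not covered, and $\varepsilon_n$ is not explicit. Likewise, we do not reach $m^*-1$ when $m<n+1$.
\end{remark}

We prove Theorems~\ref{Th1} and~\ref{Th2} in Section~\ref{Sec2}, Theorem~\ref{Th3} in Section~\ref{Sec3} and Theorem~\ref{Th4} in Section~\ref{Sec4}. As in~\cite{SZ1,So}, we combine universal integral bounds (Lemma~\ref{Lem1}) with a Pohozaev identity (Lemma~\ref{Lem3}; see also Garofalo and Lanconelli~\cite{GL}). Souplet controls the boundary terms by interpolation on well-chosen spheres. In a Carnot group, these terms contain derivatives along the higher layers, and we proceed differently. We use the identity only across annuli on which the solution does not concentrate, where all derivatives are under control. It then shows that no such annulus can surround a sharp peak. Hence every peak is surrounded by many others, at all large scales. A counting argument (Lemma~\ref{Lem4}), based on the doubling lemma of~\cite{PQS}, shows that the peaks behave like a set of dimension at least one. On the other hand, the integral bounds limit this dimension to $Q-2-\max(\alpha,\beta)$.

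For existence, we follow the classical idea that a Pohozaev obstruction forces approximate solutions to blow up. Theorem~\ref{Th3} uses a sign argument that goes back to Schoen's analysis of isolated blow-up points~\cite{Sc}. It is the only result here that depends on the classification theorems quoted above.

\section{Proofs of Theorems~\ref{Th1} and~\ref{Th2}}\label{Sec2}

We let $(X_j)$ be a basis of the first layer of the Lie algebra of $\G$, viewed as left-invariant vector fields. We denote by $d$ the Carnot--Carath\'eodory distance and by $B_r(x)$ its open balls, and we write $|x|:=d(0,x)$ and $B_r:=B_r(0)$. We let $D_r$ be the dilations and $Z$ their generator, so that
$$Zw(x)=\frac{d}{dr}\Big|_{r=1}w(D_rx)\quad\text{and}\quad\Div Z=Q.$$
The fundamental solution $\Gamma(x,y)$ of $L$ is symmetric, left-invariant, homogeneous of degree $2-Q$ and comparable to $d(x,y)^{2-Q}$. We set $Gf:=\int\Gamma(\cdot,y)f(y)\,dy$. Besides the maximum principle, we use two standard facts (see Folland~\cite{Fo} and~\cite[Chapters~5 and~9]{BLU}).
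\begin{itemize}
\item[(F1)] If $w\ge0$ is continuous in $\G$ and $Lw\ge0$ as a distribution, then $w=G(Lw)+\inf w$. In particular, either $w>0$ or $w\equiv0$.
\item[(F2)] If $w$ and $Lw$ are bounded in a ball, then $w$ satisfies a H\"older estimate in smaller balls. Interior Schauder estimates of all orders hold in the Folland--Stein H\"older spaces, and they control all ordinary derivatives.
\end{itemize}
Positive continuous solutions of \eqref{LE} are therefore smooth. When $pq>1$, we have $p\beta=\alpha+2$ and $q\alpha=\beta+2$, so \eqref{LE} is invariant under
\begin{equation}\label{Scal}
(u,v)\longmapsto\left(r^\alpha u(yD_r\,\cdot),\,r^\beta v(yD_r\,\cdot)\right)\qquad(y\in\G,\ r>0).
\end{equation}
The letters $c$ and $C$ denote positive constants which may change from line to line.

\smallskip
The first lemma is well known in $\R^N$ (see~\cite{SZ1,So}).

\begin{lemma}\label{Lem1}
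Let $(u,v)$ be a positive solution of \eqref{LE}. Then $pq>1$, $u=G(v^p)$, $v=G(u^q)$, and for all $x\in\G$ and $r>0$,
\begin{equation}\label{Morrey}
\int_{B_r(x)}v^p\le Cr^{Q-2-\alpha}\quad\text{and}\quad\int_{B_r(x)}u^q\le Cr^{Q-2-\beta}.
\end{equation}
If $p=q$, then $u=v$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem1}]
We set $A:=r^{2-Q}\int_{B_r(x)}v^p$ and $A':=r^{2-Q}\int_{B_r(x)}u^q$. By (F1), $u\ge cA$ and $v\ge cA'$ in $B_r(x)$. Hence $A'\ge cr^2A^q$ and $A\ge cr^2(A')^p$, so that
$$A\ge cr^{2+2p}A^{pq}.$$
Since $A\le Cu(x)$ for all $r$, this forces $pq>1$. It then gives $A\le Cr^{-\alpha}$, and by symmetry $A'\le Cr^{-\beta}$. This proves \eqref{Morrey}. It follows that $\inf u=\inf v=0$, and (F1) gives the representation formulas.

If $p=q$, then Kato's inequality gives $L|u-v|\le0$. Thus $w:=u+v-|u-v|\ge0$ satisfies $Lw\ge u^p+v^p$. By (F1), $w\ge G(u^p+v^p)=u+v$, and so $u=v$.
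\end{proof}

Next, we prove a Harnack inequality, which allows one of the exponents to be less than $1$.

\begin{lemma}\label{Lem2}
Let $pq>1$ and $K\ge1$. Let $u,v$ be smooth positive functions in $\G$ with $Lu,Lv\ge0$. Assume that in $B_1$,
$$Lu=av^p,\quad Lv=au^q,\quad K^{-1}\le a\le K\quad\text{and}\quad u,v\le K.$$
Set $i:=\inf_{B_1}u$ and $i':=\inf_{B_1}v$. Then
\begin{equation}\label{Harn}
(i')^p\le Ci,\quad i^q\le Ci',\quad\sup_{B_{1/2}}u\le Ci\quad\text{and}\quad\sup_{B_{1/2}}v\le Ci'.
\end{equation}
If $a\equiv1$, then the derivatives of any given order of $u/i$, $v/i'$, $(u/i)^q$ and $(v/i')^p$ are bounded in $B_{1/4}$. The constants depend only on $\G$, $L$, $K$, $p$, $q$ and the order, and are locally uniform in $(p,q)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem2}]
By (F1), $i\ge c\int_{B_1}Lu\ge c(i')^p$, and likewise $i'\ge ci^q$. Let $0<\tau\le1$, $|x|\le1-\tau$ and $x'\in B_1$. If $d(x,y)\ge\tau$, then $\Gamma(x,y)\le C\tau^{2-Q}\Gamma(x',y)$. Splitting the integral in (F1) at $B_\tau(x)$, we obtain
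$$u(x)\le C\tau^{2-Q}i+C\tau^2\sup_{B_\tau(x)}v^p.$$
The corresponding estimate holds for $v$. We set $S(r):=\sup_{B_r}u$ and $N:=(Q-2)\max(1,p)$. We combine the two estimates and use $(i')^p\le Ci$ and $S^{pq}\le CS$. This gives
$$S(r)\le C\tau^{-N}i+C\tau^2S(r+2\tau)\quad\text{whenever }r+2\tau\le1.$$
We choose $\tau_0\le1/8$ such that $C\tau_0^2\le2^{-N-1}$, and we iterate from $r=1/2$ with $\tau=2^{-j}\tau_0$, $j\ge0$. Since $S\le K$, we obtain
$$S(1/2)\le Ci\sum_{j\ge0}2^{Nj}2^{-(N+1)j}\le Ci.$$
The estimate for $v$ is symmetric.

If $a\equiv1$, then $u/i$ and $v/i'$ lie between $1$ and $C$ in $B_{1/2}$. They solve a system of the form \eqref{LE} with constant coefficients $(i')^p/i$ and $i^q/i'$, which are bounded. The last assertion follows from (F2) by bootstrapping.
\end{proof}

We write the Pohozaev identity in terms of potentials.

\begin{lemma}\label{Lem3}
Let $u,v$ be smooth and positive, and let $\chi\ge0$ be smooth with compact support. Set $u_\chi:=G(\chi v^p)$ and $v_\chi:=G(\chi u^q)$. Then
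\begin{multline}\label{Poh}
\sigma\int\chi u^qu_\chi+\int\chi u^q\Big(Z+\frac Q{q+1}\Big)(u-u_\chi)+\int\chi v^p\Big(Z+\frac Q{p+1}\Big)(v-v_\chi)\\
=-\int Z\chi\,\Big(\frac{u^{q+1}}{q+1}+\frac{v^{p+1}}{p+1}\Big).
\end{multline}
The identity also holds if $\chi$ and $Z\chi$ decay exponentially, provided that $u,v,u_\chi,v_\chi$ and their images under $Z$ grow at most polynomially.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem3}]
Since $\Div Z=Q$, we have
$$\int\chi u^q\Big(Z+\frac Q{q+1}\Big)u=-\int Z\chi\,\frac{u^{q+1}}{q+1},$$
and similarly for $v$. The symmetry and homogeneity of $\Gamma$ give
$$\int\chi u^q\,(u_\chi\circ D_r)=r^{2-Q}\int\chi v^p\,(v_\chi\circ D_{1/r}).$$
Taking $r=1$, and then differentiating at $r=1$, we obtain
$$\int\chi u^qu_\chi=\int\chi v^pv_\chi\quad\text{and}\quad\int\chi u^qZu_\chi+\int\chi v^pZv_\chi=(2-Q)\int\chi u^qu_\chi.$$
These identities together give \eqref{Poh}.
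\end{proof}

Given a continuous function $\varrho:\G\to(0,\infty)$, we say that $y$ is a \emph{peak} if $\varrho\ge\varrho(y)/2$ in $B_{\varrho(y)}(y)$. We use the doubling lemma of~\cite{PQS} in the following form:
\begin{equation}\label{Doub}
\text{for each $x$, there is a peak $y$ with $\varrho(y)\le\varrho(x)$ and $d(x,y)\le2\varrho(x)$.}
\end{equation}
Indeed, if $x$ is not a peak, we move by less than $\varrho(x)$ to a point where $\varrho$ is less than $\varrho(x)/2$, and we repeat. The process stops, because it stays in $B_{2\varrho(x)}(x)$, where $\inf\varrho>0$.

The next lemma is a version of the elementary fact that a set without annular gaps has dimension close to one.

\begin{lemma}\label{Lem4}
Let $\varrho:\G\to(0,\infty)$ be continuous, $\mu$ be a Borel measure on $\G$, and $k<1$. Then the following three properties cannot all hold.
\begin{itemize}
\item[(a)] There is $C_0$ such that $\mu(B_r(x))\le C_0r^k$ for all $x\in\G$ and $r>0$.
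\item[(b)] There is $c_0>0$ such that $\mu(B_{\varrho(y)}(y))\ge c_0\varrho(y)^k$ for every peak $y$.
\item[(c)] For each $\delta\in(0,1/16]$, there is $\varepsilon(\delta)\in(0,1/8]$ with the following property. If $y$ is a peak, $\varrho(y)\le\varepsilon(\delta)r$ and $r/4\le s\le3r/4$, then there is a point $x$ with $|d(x,y)-s|\le\delta r$ and $\varrho(x)\le\delta r$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem4}]
We assume (a), (b) and (c), and we set $\theta(y,r):=r^{-k}\mu(B_r(y))$. Let $y$ be a peak with $\varrho(y)\le\varepsilon(\delta)r$. For each integer $j$ with $0\le j\le1/(16\delta)$, we set $s_j:=r/4+8j\delta r$. By (c) and \eqref{Doub}, there are peaks $y_j$ with
$$\varrho(y_j)\le\delta r\quad\text{and}\quad|d(y_j,y)-s_j|\le3\delta r.$$
The balls $B_{\delta r}(y_j)$ are disjoint and contained in $B_r(y)$, and there are at least $1/(16\delta)$ of them. Therefore
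\begin{equation}\label{Branch}
\theta(y,r)\ge\frac{\delta^{k-1}}{16}\,\min_j\theta(y_j,\delta r).
\end{equation}

Since $k<1$, we can fix $\delta_0\in(0,1/16]$ such that $\delta_0^{k-1}\ge16$. We set $c_1:=c_0\min(1,\varepsilon(\delta_0)^k)$, and we claim that
\begin{equation}\label{Low}
\theta(y,r)\ge c_1\quad\text{for every peak $y$ and every $r\ge\varrho(y)$.}
\end{equation}
If $\varepsilon(\delta_0)r<\varrho(y)\le r$, this follows from (b). So if \eqref{Low} fails for a pair $(y,r)$, then $\varrho(y)\le\varepsilon(\delta_0)r$. By \eqref{Branch}, it then also fails for a pair $(y',\delta_0r)$, where $y'$ is a peak, $\varrho(y')\le\delta_0r$ and $B_{\delta_0r}(y')\subset B_r(y)$. Repeating this step gives points of $B_r(y)$ at which $\varrho$ tends to $0$. This is impossible, and \eqref{Low} follows.

Finally, we take any peak $y$, any $\delta\in(0,1/16]$ and $r:=\varrho(y)/\varepsilon(\delta)$. Then (a), \eqref{Branch} and \eqref{Low} give $C_0\ge c_1\delta^{k-1}/16$. This is false for small $\delta$.
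\end{proof}

We now prove the two parts of Theorem~\ref{Th2}, and then deduce Theorem~\ref{Th1}.

\begin{proof}[Proof of Theorem~\ref{Th2} (i)]
Assume that $(u,v)$ is a positive solution. By Lemma~\ref{Lem1}, $pq>1$. We may assume that $\alpha\ge\beta$. We will contradict Lemma~\ref{Lem4} with
\begin{equation}\label{Rho}
\varrho:=\left(u^{1/\alpha}+v^{1/\beta}\right)^{-1},\quad d\mu:=v^p\,dx\quad\text{and}\quad k:=Q-2-\alpha<1.
\end{equation}
Property (a) is contained in \eqref{Morrey}.

Let $y$ be a peak. After the rescaling \eqref{Scal} with $r=\varrho(y)$, both functions are bounded by a constant in $B_1$, and one of them is at least $c$ at the origin. By \eqref{Harn}, both are at least $c$ in $B_1$. In the original variables,
\begin{equation}\label{Peak}
u\ge c\varrho(y)^{-\alpha}\quad\text{and}\quad v\ge c\varrho(y)^{-\beta}\quad\text{in }B_{\varrho(y)}(y).
\end{equation}
Since $Q-p\beta=k$, this gives (b).

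To prove (c), we use \eqref{Scal} to assume that $y=0$ and $r=1$. We suppose that $\varrho(0)\le1/8$ and that $\varrho>\delta$ in the annulus $\{|\,|x|-s|\le\delta\}$, where $1/4\le s\le3/4$. It suffices to bound $\varrho(0)$ from below by a positive number independent of $s$ and of the solution. We write $C_\delta$ for constants which depend only on $\delta$, $\G$, $L$, $p$ and $q$.

We have $u,v\le C_\delta$ in the annulus. By Lemma~\ref{Lem2}, applied in balls of radius $\delta/2$, the derivatives of any given order of $u^q$ and $v^p$ are bounded by $C_\delta$ in $\{|\,|x|-s|\le\delta/2\}$. By mollifying the characteristic function of $B_s$, we obtain a cutoff function $\chi$ such that
\begin{equation}\label{Cut}
0\le\chi\le1,\quad\chi=1\text{ in }B_{s-\delta/4}\quad\text{and}\quad\chi=0\text{ outside }B_{s+\delta/4},
\end{equation}
and whose derivatives of any given order are bounded by $C_\delta$.

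The function $w:=u-u_\chi=G((1-\chi)v^p)$ satisfies $0\le w\le u$ and is $L$-harmonic in $B_{s-\delta/4}$. The maximum principle gives $w\le C_\delta$ in $B_{s+\delta/2}$. In that ball, $Lw=(1-\chi)v^p$ has bounded derivatives. By (F2), $w+|Zw|\le C_\delta$ on $\supp\chi$. The same holds for $v-v_\chi$. Moreover, $\int\chi(u^q+v^p)\le C$ by \eqref{Morrey}, and $Z\chi$ is supported in the annulus. Therefore \eqref{Poh} gives
$$\sigma\int\chi u^qu_\chi\le C_\delta.$$
On the other hand, $\chi=1$ in $B_{\varrho(0)}$, and so \eqref{Peak} gives
$$\int\chi u^qu_\chi\ge c\varrho(0)^{2-Q}\int_{B_{\varrho(0)}}u^q\int_{B_{\varrho(0)}}v^p\ge c\varrho(0)^{Q-2-\alpha-\beta}.$$
Since $\sigma>0$ and $\alpha+\beta>Q-2$, we obtain the required lower bound on $\varrho(0)$. Thus (c) holds, which contradicts Lemma~\ref{Lem4}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2} (ii)]
The condition $\sigma\le0$ implies that $pq>1$. We fix a polynomial $P$ on $\G$ which is homogeneous of some degree $\ell>0$ and positive away from $0$, and we set
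$$a:=\exp\big(-(1+P)^{1/\ell}\big).$$
The horizontal derivatives of $\ln a$ of every positive order are bounded. In particular, $|\ln a(x)-\ln a(y)|\le Cd(x,y)$. Also, $-Za=aP(1+P)^{1/\ell-1}\ge0$, and $-Za\ge ca$ outside $B_1$.

\smallskip
\emph{Step 1: approximate solutions.} For bounded continuous $v\ge0$, we set
$$T(v):=G\big(a\,(G(av^p))^q\big).$$
The map $T$ is homogeneous of degree $pq$. It is continuous and compact for the supremum norm $\|\cdot\|$, by (F2) and because $Ga$ tends to $0$ at infinity. For $t>0$, we define
$$\Psi(v):=\begin{cases}T(v)+t-\|T(v)\|&\text{if }\|T(v)\|\le t,\\ t\,T(v)/\|T(v)\|&\text{otherwise.}\end{cases}$$
Schauder's theorem gives a fixed point of $\Psi$ in $\{0\le v\le t\}$, and its norm is $t$. In the second case, we have $v=\lambda T(v)$ for some $\lambda>0$, and then $\lambda^{1/(pq-1)}v$ is a fixed point of $T$. In both cases, we thus obtain bounded positive functions with
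$$u=G(av^p)\quad\text{and}\quad v=G(au^q)+\tau,$$
where $\tau\ge0$ is a constant, which is $0$ in the second case.

These functions are at least $c(1+|x|)^{2-Q}$ for some $c>0$. By (F2), their derivatives grow at most polynomially. Lemma~\ref{Lem3} with $\chi=a$ then gives
$$\sigma\int au^{q+1}+\frac{Q\tau}{p+1}\int av^p=\int|Za|\Big(\frac{u^{q+1}}{q+1}+\frac{v^{p+1}}{p+1}\Big).$$
Since $\sigma\le0$, we must have $\tau>0$. So the second case does not occur, and $\|v\|=t$. Moreover, with $C$ independent of $t$,
\begin{equation}\label{En}
\int_{\G\setminus B_1}a\left(u^{q+1}+v^{p+1}\right)\le C\tau\int av^p.
\end{equation}

\smallskip
\emph{Step 2: blow-up.} We claim that
$$S_t:=\max_\G\,a^{1/2}\left(u^{1/\alpha}+v^{1/\beta}\right)\to\infty\quad\text{as }t\to\infty.$$
Suppose that $S_t$ stays bounded along a sequence $t\to\infty$. Then $u$ and $v$ are uniformly bounded in $B_1$, and so $\tau\le C$. By \eqref{En} and H\"older's inequality, $\int a(u^{q+1}+v^{p+1})\le C$.

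For each $x\in\G$, the functions $a(x)^{\alpha/2}u(x\,\cdot)$ and $a(x)^{\beta/2}v(x\,\cdot)$ satisfy the assumptions of Lemma~\ref{Lem2} with the coefficient $a(x\,\cdot)/a(x)$ and a uniform constant $K$. Hence $u(x)\le C\inf_{B_1(x)}u$, and the integral bound gives $au^{q+1}\le C$ in $\G$. It follows that
$$v\le C\,G\big(a^{1/(q+1)}\big)+\tau\le C.$$
This contradicts $\|v\|=t$ and proves the claim.

\smallskip
\emph{Step 3: conclusion.} We let $x_t$ be a point where $S_t$ is attained, and we set $r:=1/S_t$,
$$\tilde u:=\big(r\,a(x_t)^{1/2}\big)^\alpha u(x_tD_r\,\cdot),\quad\tilde v:=\big(r\,a(x_t)^{1/2}\big)^\beta v(x_tD_r\,\cdot)\quad\text{and}\quad\tilde a:=\frac{a(x_tD_r\,\cdot)}{a(x_t)}.$$
Then $L\tilde u=\tilde a\tilde v^p$, $L\tilde v=\tilde a\tilde u^q$, and $\tilde a\to1$ locally uniformly. Moreover, $\tilde u^{1/\alpha}+\tilde v^{1/\beta}\le\tilde a^{-1/2}$, with equality at $0$. By (F2), a subsequence converges locally uniformly to a bounded, nonnegative, nonzero solution of \eqref{LE}. By (F1), one component of the limit is positive, and then so is the other.
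\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th1}]
Here $Q=4$. If $\sigma>0$ and $pq>1$, then $\alpha+\beta>2$, and so $\max(\alpha,\beta)>1=Q-3$. Thus Theorem~\ref{Th2} covers all $p,q>0$.
\end{proof}

\section{Proof of Theorem~\ref{Th3}}\label{Sec3}

In this section, $\G=\H^n$ with $n\ge2$. We use two results on positive solutions of $LU=U^p$ in $\H^n$.
\begin{itemize}
\item[(R1)] There are none if $1<p<\frac{n+2}{n}$ (Ma and Ou~\cite{MO}).
\item[(R2)] If $p=\frac{n+2}{n}$, then each bounded one is a Jerison--Lee bubble, and therefore satisfies $U\le C(1+|x|)^{2-Q}$ (Flynn and V\'etois~\cite{FV} for $n=2$, and Li~\cite[Theorem~1.1]{Li} for all $n\ge2$).
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{Th3}]
Existence follows from Theorem~\ref{Th2} (ii). Assume by contradiction that \eqref{LE} has positive solutions for exponents $(p_j,q_j)$ with $\sigma_j>0$ and $p_j-q_j\to0$. By Theorem~\ref{Th2} (i), $p_jq_j>1$ and $\max(\alpha_j,\beta_j)\le Q-3$. Up to a subsequence, $p_j$ and $q_j$ therefore tend to some $p_0\in(1,\frac{n+2}{n}]$.

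\smallskip
\emph{Step 1: convergence to a bubble.} For fixed $j$, we apply \eqref{Doub} to $K\varrho$, where $\varrho$ is as in \eqref{Rho}. We rescale so that $\varrho=1$ at the resulting point, and we let $K\to\infty$. By (F1) and (F2), this gives a positive solution $(u_j,v_j)$ whose function $\varrho_j$ satisfies
$$\varrho_j(0)=1\quad\text{and}\quad\varrho_j\ge1/2\ \text{ in }\H^n.$$
Along a subsequence, $(u_j,v_j)$ converges locally uniformly to a bounded positive solution with $p=q=p_0$. By Lemma~\ref{Lem1}, the limit has the form $(U,U)$. By (R1), $p_0=\frac{n+2}{n}$, and so $\alpha_j,\beta_j\to n$. By (R2), $\kappa:=\int U^{p_0}$ is finite, and there is $A>0$ such that
$$U(x)\le A(1+|x|)^{2-Q}\quad\text{and}\quad\kappa\,\Gamma(x,0)\le A|x|^{2-Q}.$$
We consider the inequality
\begin{equation}\label{Dec}
u_j(x)+v_j(x)<3A(1+|x|)^{2-Q}.
\end{equation}
If it holds everywhere, we set $R_j:=j+1/\sigma_j$. Otherwise, we let $x_j$ be a point closest to the origin at which it fails, and we set $R_j:=|x_j|$. In both cases, $R_j\to\infty$ and \eqref{Dec} holds in $B_{R_j}$.

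\smallskip
\emph{Step 2: the Pohozaev identity at scale $R_j$.} We set
$$\hat u_j:=R_j^{Q-2}\,u_j\circ D_{R_j},\quad\hat v_j:=R_j^{Q-2}\,v_j\circ D_{R_j},\quad f_j:=L\hat u_j\quad\text{and}\quad g_j:=L\hat v_j.$$
Then
$$f_j=R_j^{Q-p_j(Q-2)}\hat v_j^{\,p_j}\quad\text{and}\quad g_j=R_j^{Q-q_j(Q-2)}\hat u_j^{\,q_j},$$
and both exponents of $R_j$ tend to $-2$. By \eqref{Dec}, $\hat u_j$ and $\hat v_j$ are locally bounded in $B_1\setminus\{0\}$. Since $\alpha_j,\beta_j<Q-2$, Lemma~\ref{Lem2} applies to $(u_j,v_j)$ at the corresponding points, on balls of radius comparable to $R_j$. Hence $f_j,g_j\to0$ in $C^\infty_{\rm loc}(B_1\setminus\{0\})$.

We fix a cutoff function $0\le\chi\le1$, equal to $1$ in $B_{1/4}$ and supported in $B_{1/2}$. By \eqref{Dec} and dominated convergence, $\chi f_j$ and $\chi g_j$ converge weakly to $\kappa$ times the Dirac mass at $0$. We set
$$h_j:=G((1-\chi)f_j)\quad\text{and}\quad\tilde h_j:=G((1-\chi)g_j).$$
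Then $0\le h_j\le\hat u_j$ and $0\le\tilde h_j\le\hat v_j$. By the maximum principle and (F2), $h_j$ and $\tilde h_j$ are bounded in $C^2$ near $\supp\chi$.

We apply \eqref{Poh} to $(u_j,v_j)$ with the cutoff function $\chi\circ D_{1/R_j}$, and we multiply by $R_j^{Q-2}$. The right-hand side then tends to $0$ by \eqref{Dec}. Denoting by $I_j$ the first integral in \eqref{Poh}, we obtain
$$\sigma_jR_j^{Q-2}I_j+\int\chi g_j\Big(Z+\frac Q{q_j+1}\Big)h_j+\int\chi f_j\Big(Z+\frac Q{p_j+1}\Big)\tilde h_j=o(1).$$
Since $Z$ vanishes at the origin, this becomes
$$\sigma_jR_j^{Q-2}I_j+\frac{\kappa Q}{p_0+1}\big(h_j(0)+\tilde h_j(0)\big)=o(1).$$
All the terms on the left are nonnegative, and $I_j\ge c$. Thus $\sigma_jR_j^{Q-2}\to0$, which excludes the choice $R_j=j+1/\sigma_j$ for large $j$. So $x_j$ exists for large $j$, and
\begin{equation}\label{Out}
h_j(0)+\tilde h_j(0)\to0.
\end{equation}

\smallskip
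\emph{Step 3: conclusion.} It follows from \eqref{Out} that the integral of $v_j^{p_j}$ over $B_{3R_j}\setminus B_{R_j/2}$ tends to $0$. On the other hand, the constant in \eqref{Peak} is uniform in $j$. So for every peak $y$ of $\varrho_j$,
$$\int_{B_{\varrho_j(y)}(y)}v_j^{p_j}\ge c\varrho_j(y)^{Q-2-\alpha_j}\ge c,$$
where we used $\varrho_j\ge1/2$. For large $j$, none of these balls can therefore lie in $B_{3R_j}\setminus B_{R_j/2}$. By \eqref{Doub}, we obtain $\varrho_j\ge R_j/16$ in $B_{R_j/16}(x_j)$.

We now apply Lemma~\ref{Lem2} in this ball. Since equality holds in \eqref{Dec} at $x_j$, the functions $\hat u_j$ and $\hat v_j$ are uniformly bounded in $B_{1/32}(\hat x_j)$, where $\hat x_j:=D_{1/R_j}x_j$. Hence $f_j,g_j\to0$ uniformly in that ball. Outside it, $\Gamma(\hat x_j,\cdot)\le C\,\Gamma(0,\cdot)$. By \eqref{Out}, it follows that $h_j(\hat x_j)+\tilde h_j(\hat x_j)\to0$. Lemma~\ref{Lem1} then gives
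$$3A+o(1)=\hat u_j(\hat x_j)+\hat v_j(\hat x_j)=2\kappa\,\Gamma(\hat x_j,0)+o(1)\le2A+o(1),$$
which is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{Th4}}\label{Sec4}

In this section, $\G=\H^n$, $2\le m<Q$ and $q>m-1$. We now set $\alpha:=\frac{m}{q-m+1}$, so that \eqref{QL} is invariant under $u\mapsto r^\alpha u(yD_r\,\cdot)$.

A vector field $W$ is a \emph{contact field} if its flow preserves the horizontal distribution. The field $Z$ is one. If $\Theta$ is the standard contact form, then for each smooth function $h$ there is a unique contact field $W$ with $\Theta(W)=h$, and it depends linearly on $h$ and $\nabla h$ (see Kor\'anyi and Reimann~\cite{KR}). The flow $\Phi_t$ of a compactly supported contact field satisfies
$$\nabla(w\circ\Phi_t)=\big(I+tH+O(t^2)\big)\,(\nabla w)\circ\Phi_t,$$
where the matrix $H$ is bounded in terms of $W$ and its first derivatives. On any open set where $W=Z$, we have $H=I$.

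The following lemma replaces Lemma~\ref{Lem3}. Its proof requires no estimate on the vertical derivative of $u$.

\begin{lemma}\label{Lem5}
Let $u$ be a positive solution of \eqref{QL} and $W$ be a compactly supported contact field. Then
\begin{equation}\label{Stat}
\int|\nabla u|^{m-2}\langle H\nabla u,\nabla u\rangle=\int\Big(\frac{|\nabla u|^m}{m}-\frac{u^{q+1}}{q+1}\Big)\Div W.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lem5}]
We set $u_t:=u\circ\Phi_t$. We first show that
\begin{equation}\label{Small}
\int|u_t-u|^2=o(|t|)\quad\text{as }t\to0.
\end{equation}
Let $w$ be compactly supported with $w,\nabla w\in L^2$, and let $M$ be the maximal function of $|\nabla w|$. The Poincar\'e inequality gives
$$|w(x)-w(y)|\le Cd(x,y)\big(M(x)+M(y)\big)$$
for $x$ and $y$ outside a null set (see~\cite[Section~3]{HK}). Since $d(x,\Phi_t(x))\le C|t|^{1/2}$, we obtain
$$\int|w\circ\Phi_t-w|^2\le C|t|\int|\nabla w|^2.$$
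If $w$ is smooth, then the left-hand side is $O(t^2)$. By density, it is $o(|t|)$ for every $w$ as above. Since $m\ge2$, this applies to the product of $u$ with a cutoff function, which proves \eqref{Small}.

We now use convexity, then \eqref{QL} tested with $u_t-u$, then Taylor's formula and \eqref{Small}. This gives
\begin{align*}
\int\frac{|\nabla u_t|^m-|\nabla u|^m}{m}&\ge\int|\nabla u|^{m-2}\langle\nabla u,\nabla(u_t-u)\rangle=\int u^q(u_t-u)\\
&=\int\frac{u_t^{q+1}-u^{q+1}}{q+1}+o(|t|).
\end{align*}
After the change of variables $x\mapsto\Phi_t(x)$, the first and last integrals are differentiable in $t$. They vanish at $t=0$, and $t$ may have either sign, so their derivatives at $0$ are equal. This is \eqref{Stat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th4}]
Assume that $u$ is a positive solution. We will contradict Lemma~\ref{Lem4} with
$$\varrho:=u^{-1/\alpha},\quad d\mu:=u^q\,dx\quad\text{and}\quad k:=Q-q\alpha=Q-m-(m-1)\alpha.$$
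The condition $q<m^*-1$ is equivalent to $(q+1)\alpha>Q$, and also to $\alpha>\frac{Q-m}{m}$. If $m\ge n+1=Q/2$, it gives $k<\frac{Q-m}{m}\le1$. In the other case of the theorem, $k<1$ by assumption.

Property (a) follows from the usual test function argument (see~\cite{DM,SZ3}), which we recall. By scaling, it suffices to consider $B_1$. We take a cutoff function $\varphi$ equal to $1$ in $B_1$, a large number $\ell$, and $\gamma\in(0,m-1)$ such that $(1+\gamma)(m-1)<q-\gamma$. Testing \eqref{QL} with $u^{-\gamma}\varphi^\ell$ and using Young's inequality, we obtain
$$\int\left(u^{q-\gamma}+u^{-\gamma-1}|\nabla u|^m\right)\varphi^\ell\le C\int u^{m-1-\gamma}\varphi^{\ell-m}\le\frac12\int u^{q-\gamma}\varphi^\ell+C.$$
So the left-hand side is bounded by a universal constant. Testing with $\varphi^\ell$ then gives
$$\int u^q\varphi^\ell\le C\int u^{-\gamma-1}|\nabla u|^m\varphi^\ell+C\int u^{(1+\gamma)(m-1)}\varphi^{\ell-m}\le C.$$

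Let $y$ be a peak. After rescaling by $\varrho(y)$, we have $u(0)=1$, and the right-hand side of \eqref{QL} is $u^{m-1}$ times a function bounded by a constant in $B_1$. The Harnack inequality of Capogna, Danielli and Garofalo~\cite{CDG} gives $u\ge c$ in a ball of fixed radius. In the original variables,
\begin{equation}\label{Peak2}
\int_{B_{\varrho(y)}(y)}u^q\ge c\varrho(y)^k\quad\text{and}\quad\int_{B_{\varrho(y)}(y)}u^{q+1}\ge c\varrho(y)^{Q-(q+1)\alpha}.
\end{equation}
In particular, (b) holds.

To prove (c), we again assume that $y=0$, $r=1$, $\varrho(0)\le1/8$, and $\varrho>\delta$ in $\{|\,|x|-s|\le\delta\}$. Then $u\le C_\delta$ in this annulus, and Caccioppoli's inequality gives
$$\int_{\{|\,|x|-s|\le\delta/2\}}\left(|\nabla u|^m+u^{q+1}\right)\le C_\delta.$$
We take $\chi$ as in \eqref{Cut}, and we let $W$ be the contact field with $\Theta(W)=\chi\,\Theta(Z)$. It equals $Z$ in $B:=B_{s-\delta/4}$, it is supported in $\supp\chi$, and it is bounded in $C^1$ by $C_\delta$. Therefore \eqref{Stat} gives
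$$\left|\frac{Q}{q+1}\int_Bu^{q+1}-\frac{Q-m}{m}\int_B|\nabla u|^m\right|\le C_\delta.$$
Testing \eqref{QL} with $\chi u$, we also obtain
$$\left|\int_B|\nabla u|^m-\int_Bu^{q+1}\right|\le C_\delta.$$
Since $\frac Q{q+1}>\frac{Q-m}m$, it follows that $\int_Bu^{q+1}\le C_\delta$. As $(q+1)\alpha>Q$, the second estimate in \eqref{Peak2} then bounds $\varrho(0)$ from below by a positive number depending only on $\delta$, $n$, $m$ and $q$. Thus (c) holds, which contradicts Lemma~\ref{Lem4}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCC} I. Birindelli, I. Capuzzo Dolcetta, and A. Cutr\`\i, \emph{Liouville theorems for semilinear equations on the Heisenberg group}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{14} (1997), 295--308.

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli, and F. Uguzzoni, \emph{Stratified Lie groups and potential theory for their sub-Laplacians}, Springer, Berlin, 2007.

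\bibitem{CDG} L. Capogna, D. Danielli, and N. Garofalo, \emph{An embedding theorem and the Harnack inequality for nonlinear subelliptic equations}, Comm. Partial Differential Equations \textbf{18} (1993), 1765--1794.

\bibitem{CLMR} G. Catino, Y. Y. Li, D. D. Monticelli, and A. Roncoroni, \emph{A Liouville theorem in the Heisenberg group}, arXiv:2310.10469.

\bibitem{DM} L. D'Ambrosio and E. Mitidieri, \emph{A priori estimates, positivity results, and nonexistence theorems for quasilinear degenerate elliptic inequalities}, Adv. Math. \textbf{224} (2010), 967--1020.

\bibitem{EK} A. El Hamidi and M. Kirane, \emph{Nonexistence results of solutions to systems of semilinear differential inequalities on the Heisenberg group}, Abstr. Appl. Anal. (2004), 155--164.

\bibitem{FV} J. Flynn and J. V\'etois, \emph{Liouville-type results for the CR Yamabe equation in the Heisenberg group}, arXiv:2310.14048.

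\bibitem{Fo} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. \textbf{13} (1975), 161--207.

\bibitem{GL} N. Garofalo and E. Lanconelli, \emph{Existence and nonexistence results for semilinear equations on the Heisenberg group}, Indiana Univ. Math. J. \textbf{41} (1992), 71--98.

\bibitem{GV} N. Garofalo and D. Vassilev, \emph{Regularity near the characteristic set in the non-linear Dirichlet problem and conformal geometry of sub-Laplacians on Carnot groups}, Math. Ann. \textbf{318} (2000), 453--516.

\bibitem{HK} P. Haj\l asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. \textbf{145} (2000), no.~688.

\bibitem{Han} X. Han, \emph{Existence of maximizers for Hardy--Littlewood--Sobolev inequalities on the Heisenberg group}, Indiana Univ. Math. J. \textbf{62} (2013), 737--751.

\bibitem{JL} D. Jerison and J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. \textbf{1} (1988), 1--13.

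\bibitem{KR} A. Kor\'anyi and H. M. Reimann, \emph{Foundations for the theory of quasiconformal mappings on the Heisenberg group}, Adv. Math. \textbf{111} (1995), 1--87.

\bibitem{Li} Jungang Li, \emph{Classification of positive entire solutions of the CR Yamabe equation on the Heisenberg group}, arXiv:2608.10642.

\bibitem{LLM} J.-H. Li, Y.-L. Liu, and X.-N. Ma, \emph{Classification of positive entire solutions of the critical CR Yamabe equation on the Heisenberg group}, preprint (2026), as reported in~\cite{Li}.

\bibitem{MO} X.-N. Ma and Q. Ou, \emph{A Liouville theorem for a class semilinear elliptic equations on the Heisenberg group}, Adv. Math. \textbf{413} (2023), 108851.

\bibitem{Mi} E. Mitidieri, \emph{A Rellich type identity and applications}, Comm. Partial Differential Equations \textbf{18} (1993), 125--151.

\bibitem{PV} N. C. Phuc and I. E. Verbitsky, \emph{Quasilinear equations with source terms on Carnot groups}, Trans. Amer. Math. Soc. \textbf{365} (2013), 6569--6593.

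\bibitem{PQS} P. Pol\'a\v cik, P. Quittner, and Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. I}, Duke Math. J. \textbf{139} (2007), 555--579.

\bibitem{Sc} R. Schoen, \emph{On the number of constant scalar curvature metrics in a conformal class}, Differential geometry, Pitman Monogr. Surveys Pure Appl. Math. \textbf{52}, Longman, 1991, 311--320.

\bibitem{SZ1} J. Serrin and H. Zou, \emph{Non-existence of positive solutions of Lane--Emden systems}, Differential Integral Equations \textbf{9} (1996), 635--653.

\bibitem{SZ2} J. Serrin and H. Zou, \emph{Existence of positive solutions of the Lane--Emden system}, Atti Sem. Mat. Fis. Univ. Modena \textbf{46} (1998), suppl., 369--380.

\bibitem{SZ3} J. Serrin and H. Zou, \emph{Cauchy--Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities}, Acta Math. \textbf{189} (2002), 79--142.

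\bibitem{So} Ph. Souplet, \emph{The proof of the Lane--Emden conjecture in four space dimensions}, Adv. Math. \textbf{221} (2009), 1409--1427.

\bibitem{Va} D. Vassilev, \emph{Existence of solutions and regularity near the characteristic boundary for sub-Laplacian equations on Carnot groups}, Pacific J. Math. \textbf{227} (2006), 361--397.

\end{thebibliography}

\end{document}
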